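\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsfonts,amsmath}

\newcommand{\demo}{{\it Proof. }}
\newcommand{\qed}{$\Box$\bigskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Automorphisms and isomorphisms of free-by-cyclic groups in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an automorphism $\phi$ of the free group $F_n$, write $M_\phi=F_n\rtimes_\phi\Z$. We give an algorithm which computes a finite generating set of $Out(M_\phi)$ and decides whether two such groups are isomorphic, with no condition on the rank or on the growth of $\phi$. It also works relative to finitely many tuples of elements, and for isomorphisms preserving the projection to $\Z$. As a consequence, the conjugacy problem is solvable in $Out(F_n)$ and in $Aut(F_n)$, for every $n$.
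\end{abstract}

\section{Introduction}

Let $F_n$ be a free group with basis $x_1,\ldots,x_n$. Each $\phi\in Aut(F_n)$ determines a \emph{free-by-cyclic} group, its mapping torus
$$
M_\phi=\langle x_1,\ldots,x_n,t\mid tx_it^{-1}=\phi(x_i)\ \ (i=1,\ldots,n)\rangle .
$$
Our purpose is to determine $Out(M_\phi)$, and the isomorphisms $M_\phi\to M_\psi$, for arbitrary $\phi$ and $\psi$.

Maps act on the left, and capital Greek letters $\Psi,\Theta$ stand for maps between mapping tori. The class of $\phi$ in $Out(F_n)$ is $[\phi]$. We write $p\colon M_\phi\to\Z$ for the homomorphism which kills $F_n$ and sends $t$ to $1$, and we call an isomorphism \emph{positive} if it commutes with these projections. Tuples are finite, and two tuples are conjugate if a single element conjugates one to the other, entry by entry.

Bogopolski, Martino and Ventura \cite{BMV} treated the case $n=2$. From the matrix of $\phi$ they read off $Out(M_\phi)$ up to finite index, and in particular whether it is finite. They deduced that $M_\phi\cong M_\psi$ exactly when $[\phi]$ is conjugate to $[\psi]^{\pm1}$, and recorded an example of Dicks showing that this fails in rank~3. Finite generation of $Out(M_\phi)$ was later obtained by Levitt \cite{Le} when $[\phi]$ has finite order, and by Andrew and Martino \cite{AM} for linear growth and for rank~3. Recently Andrew, Guerch, Horbez and Wade \cite{AGHW} proved that $Out(M_\phi)$ is always of type VF. This guarantees that a finite generating set exists. It remains to find one from $\phi$, and to tell the groups $M_\phi$ apart.

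For positive isomorphisms, the second question is the conjugacy problem in $Out(F_n)$, which is described as open in \cite{AGHW}. Solutions are known for irreducible automorphisms \cite{Se,Lo}, atoroidal ones \cite{D}, those of linear growth \cite{CL,KLV}, unipotent ones of polynomial growth \cite{FH4}, and in rank~3 \cite{DFMT}; a general approach was proposed in the preprints \cite{Lu}. Dahmani and Touikan \cite{DT1} reduced the problem to a list of questions about mapping tori of polynomial growth, and this has been applied when the polynomial parts are unipotent linear \cite{DT2} or of finite order \cite{Bar}. For certain free-by-cyclic groups, the isomorphism problem is reduced to the conjugacy problem in \cite{JKS}.

We proceed as follows. Section~\ref{gen} contains the tools which do not depend on growth, and settles the groups with non-trivial centre. Section~\ref{pol} computes invariant trees for polynomial growth, and Section~\ref{exp} computes a substitute for the JSJ decomposition for exponential growth. In Section~\ref{pf} these are combined to prove our main result.

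\begin{thm}\label{main}
There is an algorithm which takes as input $\phi\in Aut(F_n)$ and $\psi\in Aut(F_m)$, tuples $h_1,\ldots,h_k$ in $M_\phi$, and tuples $h'_1,\ldots,h'_k$ in $M_\psi$ (with $n,m,k\geqslant0$ arbitrary), and does the following.
\begin{itemize}
\item[i)] It computes a finite generating set for the group of automorphisms of $M_\phi$ sending each $h_l$ to a conjugate of itself. For $k=0$ this gives generators of $Aut(M_\phi)$ and of $Out(M_\phi)$.
\item[ii)] It decides whether some isomorphism $M_\phi\to M_\psi$ sends each $h_l$ to a conjugate of $h'_l$, and finds one if so.
\item[iii)] It performs the same two tasks for positive automorphisms and positive isomorphisms.
\end{itemize}
\end{thm}

The following consequences extend to all ranks the isomorphism test and the finiteness test that \cite{BMV} provides in rank~2.

\begin{cor}\label{cor}
\begin{itemize}
\item[i)] The isomorphism problem is solvable in the class of all the groups $M_\phi$.
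\item[ii)] The conjugacy problem is solvable in $Out(F_n)$ and in $Aut(F_n)$, uniformly in $n$. Moreover, one can compute generators for the centraliser of any element of $Out(F_n)$.
\item[iii)] For each $n$, one can decide from $\phi\in Aut(F_n)$ whether $Out(M_\phi)$ is finite.
\end{itemize}
\end{cor}

\demo Part (i) is Theorem~\ref{main}~(ii) with $k=0$. For the rest we may assume $n\geqslant2$.

A positive isomorphism $M_\phi\to M_\psi$ amounts to some $\theta\in Aut(F_n)$ and an image $wt$ for $t$, with $w\in F_n$ and $\theta\phi\theta^{-1}(x)=w\psi(x)w^{-1}$ for all $x\in F_n$. So one exists if and only if $[\phi]$ and $[\psi]$ are conjugate. One sending $t$ to a conjugate of $t$ exists if and only if one sending $t$ to $t$ exists, that is, if and only if $\phi$ and $\psi$ are conjugate. Also, restriction maps the group of positive automorphisms of $M_\phi$ onto the centraliser of $[\phi]$. This proves (ii).

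Let $S$ be a generating tuple of $M_\phi$. An automorphism $\Psi$ is inner if and only if Theorem~\ref{main}~(ii) answers yes for the lists $(S,S)$ and $(S,\Psi(S))$. Thus we have generators of $Out(M_\phi)$ and a solution to its word problem, and if this group is finite we shall discover it. If it is infinite then it has an element of infinite order, being virtually torsion-free by \cite{AGHW}. So it is enough to decide whether a given $\Psi$ has finite order in $Out(M_\phi)$.

If it does, it has finite order on $Hom(M_\phi,\Z)$. We check this and pass to a power of $\Psi$ which is positive, with restriction $\theta$ to $F_n$. The question becomes whether $[\theta]$ has a non-zero power in $\langle[\phi]\rangle$. Let $\theta_1,\phi_1$ be positive powers of $[\theta],[\phi]$ in the torsion-free kernel of $Out(F_n)\to GL_n(\Z/3)$. They commute. The answer is clear if either is trivial, and otherwise it is yes exactly when $\theta_1=\eta^a$ and $\phi_1=\eta^b$ for some $\eta$. By \cite{Al}, the stable word lengths of the infinite order elements of $Out(F_n)$ are at least some constant $c_n>0$. This bounds $|a|$ and $|b|$, and leaves finitely many equalities $\theta_1^b=\phi_1^a$ to test. \qed

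\begin{rmk}\emph{
Our proof depends on the preprint \cite{AGHW} through Theorem~\ref{fg} below, which is used to show that a certain search stops. The trees in Section~\ref{pol} are essentially those of \cite{AM,AGHW}; we rebuild them because we must compute them. The abelian action in the proof of Proposition~\ref{step} is close in spirit to the virtually polycyclic restrictions found in \cite{AGHW}. Passing from a canonical splitting to its vertex groups is the method of \cite{Se,DG1}, and the treatment of twists by linear equations follows \cite{D,DT1,DT2}. In the exponential case we use the general plan of \cite{DT1}, but not its reduction theorem: an effective form of the Bestvina--Paulin argument \cite{P} replaces Dehn fillings, and spares us from computing presentations of the edge groups. We obtain no complexity bounds.
}\end{rmk}

\section{Results for general growth}\label{gen}

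A \emph{fibred group} is a group $M$ with a non-zero homomorphism $p\colon M\to\Z$ whose kernel $F$, the \emph{fibre}, is free of finite rank, possibly zero. It is given to an algorithm as a mapping torus $M_\phi$ together with the integer $p(t)$. Such a group is torsion-free, coherent \cite{FH1}, and residually finite \cite{Bau}, hence Hopfian. A \emph{fibred subgroup} is one of the form $\langle K,s\rangle$, where $K\leqslant F$ is finitely generated and $s\notin F$ normalises $K$. We equip it with the restriction of $p$.

A \emph{marked group} $\bM=(M,q,h)$ consists of a fibred group $M$, a map $q$ equal to $0$ or to $p$, and a finite list $h=(h_l)$ of tuples. The choice between $q=0$ and $q=p$ is made once, for all the groups under consideration. An isomorphism $\bM\to\bM'$ is an isomorphism $\Psi\colon M\to M'$ such that $q'\Psi=q$ and each $\Psi(h_l)$ is conjugate to $h'_l$. Tuples generating the trivial group can be checked at once, and we discard them.

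To \emph{solve} the pair $(\bM,\bM')$ is to decide whether an isomorphism exists, to find one if so, and to compute a finite generating set of $Aut(\bM)$. Theorem~\ref{main} says that all pairs can be solved. We shall always do this by computing generators of a subgroup $N\leqslant Aut(\bM)$ and finitely many isomorphisms $\Psi_j$ such that the cosets $\Psi_jN$ contain all isomorphisms. This suffices, because the case $\bM'=\bM$ then yields generators of $Aut(\bM)$.

All algorithms below are uniform in their input. A property is \emph{recognisable} if there is a procedure which stops exactly when it holds. An object with a recognisable property can be found by search, as soon as we know that one exists.

\begin{lem}\label{basic}
Let $M$ be a fibred group and let $y,y'\in M\setminus F$.
\begin{itemize}
\item[i)] The conjugacy problem in $M$, and membership in fibred subgroups, are decidable.
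\item[ii)] One can decide whether $y$ and $y'$ are conjugate by an element of $F$. The centraliser $C_M(y)$ is a fibred subgroup, and can be computed.
\item[iii)] One can decide whether $\langle y\rangle$ is commensurable with $\langle y'\rangle$, and whether it is commensurable with a conjugate of $\langle y'\rangle$.
\end{itemize}
\end{lem}

\demo The conjugacy problem is solved in \cite{BMMV}, and membership in $\langle K,s\rangle$ reduces, using $p$, to membership in $K$. Conjugacy by $F$ is the twisted conjugacy problem in $F$, also solved in \cite{BMMV}. The group $C_F(y)$ is the fixed subgroup of an automorphism of $F$, so its rank is at most the rank $n$ of $F$ \cite{BH}, and it is computable \cite{BM}. To get the rest of $C_M(y)$, test whether $t^jyt^{-j}$ is $F$-conjugate to $y$, for $1\leqslant j\leqslant|p(y)|$.

For (iii), pass to powers so that $y'=ay$ with $a\in F$, and put $\nu=|GL_n(\Z/3)|$. Suppose $y^m=y'^m$ with $m\geqslant1$. Then $a\in C_F(y^m)$. On this free group of rank at most $n$, the element $y$ induces an automorphism of finite order, and this order divides $\nu$. So $y^\nu$ commutes with $y'$. Hence $(y^\nu y'^{-\nu})^m=1$ and $y^\nu=y'^\nu$. It is therefore enough to compare $\nu$-th powers. \qed

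The next observation is well known; see \cite{D,AM}.

\begin{lem}\label{split}
Let $M$ act minimally on a simplicial tree $T$ with at least one edge, and suppose that $F$ fixes no edge. Then no edge stabiliser is contained in $F$. If edge stabilisers are cyclic, then vertex stabilisers are fibred subgroups.
\end{lem}

\demo The fixed set of $F$ is $M$-invariant, hence empty. The minimal subtree of $F$ is $M$-invariant, hence equal to $T$. So $F\backslash T$ is finite, and a power of $t$ acts trivially on it. This gives the first claim. If edge stabilisers are cyclic, they then meet $F$ trivially, and vertex stabilisers meet $F$ in free factors. \qed

\begin{thm}[{\cite[Theorem~1.4]{AGHW}}]\label{fg}
Let $M$ be a fibred group. The group of outer automorphisms of $M$ which act by conjugation on each member of a given finite family of finitely generated subgroups is of type VF, and so is its subgroup preserving $F$. In particular, $Aut(\bM)$ is finitely generated for every marked group $\bM$.
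\end{thm}

The following elementary device turns this existence statement into a computation.

\begin{lem}\label{kernel}
Let $\bM$ be a marked group. Let $G$ be a group with a finite generating set, let $\pi\colon G\to Aut(M)$ be a homomorphism given on the generators, and let $N$ be the normal closure in $G$ of finitely many given words. If $\pi(N)Inn(M)$ is a finite index subgroup of $Aut(\bM)$, then one can compute a finite generating set for it.
\end{lem}

\demo Let $N_r$ be generated by $Inn(M)$ and the images of the conjugates of the given words by words of length at most $r$. These groups increase to $\pi(N)Inn(M)$, which is finitely generated by Theorem~\ref{fg}. So $N_{r+1}=N_r$ for some $r$. This equality is recognisable: look for expressions of the generators of $N_{r+1}$ in those of $N_r$. We can therefore find such an $r$. Then $N_r$ is normalised by $\pi(G)$, and so it equals $\pi(N)Inn(M)$. \qed

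We finish the section with the case in which $[\phi]$ has finite order, or equivalently $M$ has non-trivial centre. We use the theorem of Dahmani and Guirardel \cite{DG1}: given two hyperbolic groups, possibly with torsion, each with a finite list of tuples, one can decide whether an isomorphism matches the tuples up to conjugacy, and one can compute generators for the group of automorphisms preserving each tuple up to conjugacy.

\begin{prop}\label{centre}
One can solve $(\bM,\bM')$ when $M$ and $M'$ have non-trivial centre.
\end{prop}

\demo If $F$ is abelian then $M$ is $\Z$, the Klein bottle group, or $\Z^2$. In the first two cases $Out(M)$ is finite and one tests each class; the third is linear algebra over $\Z$. So assume that both fibres are non-abelian.

The centre of $M$ is generated by an element $z\notin F$, found from the first inner power of $\phi$, and $Q=M/\langle z\rangle$ is virtually free. The map $\lambda=p/p(z)\colon M\to\Q$ induces $\bar\lambda\colon Q\to\Q/\Z$, and identifies $M$ with
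$$
\{(x,r)\in Q\times\Q\mid r\equiv\bar\lambda(x) \bmod \Z\}.
$$
Do the same for $M'$. The isomorphisms $M\to M'$ are exactly the maps
$$
(x,r)\mapsto(\theta(x),\,\epsilon r+\chi(x)),
$$
where $\theta\colon Q\to Q'$ is an isomorphism, $\epsilon=\pm1$, and $\chi\in Hom(Q,\Q)$ reduces to $\bar\lambda'\theta-\epsilon\bar\lambda$ modulo $\Z$. Such a map matches the tuples if and only if $\theta$ matches their images and $\chi(x)=r'-\epsilon r$ for all corresponding entries $(x,r)$ and $(x',r')$. It preserves $p$ if and only if $\chi=0$ and $\epsilon p'(z')=p(z)$.

The conditions on $\chi$ form a linear Diophantine system which depends only on the pair $(\epsilon,\bar\lambda'\theta)$, and these pairs lie in a finite set. By \cite{DG1} we can find one $\theta$ matching the tuples, if there is any, and generators for the group $G$ of automorphisms of $Q$ preserving the tuples. So we can list the pairs that occur, and find an isomorphism $\bM\to\bM'$ for each pair that admits one.

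Two isomorphisms with the same pair differ by an automorphism of $\bM$ with $\epsilon=1$ and $\bar\lambda\theta=\bar\lambda$. The group $N$ of these is generated by two kinds of elements. The first have $\chi=0$ and $\theta$ in the stabiliser of $\bar\lambda$ in $G$, a finite index subgroup whose generators we compute by Schreier's method. The second, needed only if $q=0$, have $\theta=Id$ and $\chi\in Hom(Q,\Z)$ vanishing on all entries of the tuples. \qed

\section{Polynomial growth and invariant trees}\label{pol}

A fibred group is \emph{polynomial of degree $d$} if the lengths of conjugacy classes of $F$ grow polynomially under iteration of $\phi$, with maximal degree $d$. Otherwise it is \emph{exponential}. Degree $0$ means that $[\phi]$ has finite order. Finitely generated subgroups of $F$ are undistorted, so growth in a fibred subgroup can be measured in $F$. By Macura's theorem \cite{Ma}, isomorphic polynomial groups have the same degree.

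We recall what we need about completely split train track maps \cite[Section~4]{FH2}. By \cite{FH3}, one can compute $k\geqslant1$, divisible by any prescribed integer, and such a map $f\colon\Gamma\to\Gamma$ representing $[\phi]^k$, on a graph without vertices of valence one. Its strata show whether $M$ is polynomial. If it is, then the following hold.
\begin{itemize}
\item All vertices are fixed. The edges can be ordered and oriented so that each edge $E$ is fixed or satisfies $f(E)=E\cdot u_E$, where $u_E$ is a non-trivial closed path in lower edges. The edge is \emph{linear} if $u_E$ is a Nielsen path.
\item The paths $E\cdot u_E$, and all sufficiently high tightened iterates of any circuit, are concatenations of \emph{terms} between which no cancellation occurs under iteration. A term is an edge, a Nielsen path, or an exceptional path; the last kind grows linearly.
\item Nielsen paths and exceptional paths cross only fixed and linear edges. Every periodic Nielsen path is a Nielsen path.
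\end{itemize}
So the growth degree of a non-fixed edge $E$ is one more than the largest degree of a term of $u_E$, and can be computed.

Suppose that the largest degree $D$ of an edge is at least $2$, and call the edges of degree $D$ \emph{top} edges. No $u_E$ crosses a top edge. Collapsing all other edges in the universal cover of $\Gamma$ gives a tree $T_0$ on which the lifts of $f$ induce automorphisms. Thus $M_0=\langle F,t^k\rangle$ acts on $T_0$. In particular, if a circuit crosses a top edge then so do its iterates, in which that edge eventually appears as a term. Hence $D=d$, and an element of $F$ is elliptic in $T_0$ if and only if its conjugacy class grows with degree less than $d$. If instead $D\leqslant1$, then $d\leqslant 1$, and we can test whether $[\phi]$ has finite order. So $d$ is computable.

If $H$ is $\Z$, $\Z^2$ or the Klein bottle group, let $A(H)$ be $H$ in the first two cases, and the abelian subgroup of index two in the third. Stabilisers are denoted by subscripts.

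\begin{prop}\label{tree}
Let $M$ be polynomial of degree $d\geqslant1$. One can compute a finite graph of groups decomposition of $M$ whose Bass--Serre tree $T$ has the following properties.
\begin{itemize}
\item[i)] Vertex stabilisers are fibred subgroups of degree less than $d$. Edge stabilisers are fibred subgroups, with trivial fibre if $d\geqslant2$ and infinite cyclic fibre if $d=1$.
\item[ii)] No non-trivial element fixes a segment of length $5$.
\item[iii)] Every isomorphism $M\to M'$, positive or not, induces an equivariant isomorphism $T\to T'$.
\item[iv)] To each non-trivial finitely generated elliptic subgroup $H$ one can assign a fixed vertex $v(H)$, computably and compatibly with all isomorphisms.
\item[v)] Given edges $e$ of $T$ and $e'$ of $T'$, one can compute a finite list of isomorphisms $M_e\to M'_{e'}$ which contains, up to inner automorphisms, the restriction of every isomorphism $M\to M'$ taking $e$ to $e'$.
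\item[vi)] If $d=1$ and $e$ is an edge at $v$, then $A(M_e)$ has finite index in its centraliser in $M_v$. This centraliser, and the intersection of two such centralisers at $v$, can be computed.
\end{itemize}
\end{prop}

\demo In both cases we use a tree of cylinders in the sense of \cite{GL1}.

\emph{Suppose $d\geqslant2$.} Let $\cV$ be the set of vertices $v$ of $T_0$ with $F_v\neq1$. The groups $F_v$, for $v\in\cV$, are the maximal subgroups of $F$ whose elements grow with degree less than $d$. So the whole of $M$ acts on $\cV$, with stabilisers $M_v=N_M(F_v)$ which are fibred of degree less than $d$.

The stabiliser in $M_0$ of an edge of $T_0$ is generated by the element $y$ corresponding to the lift of $f$ which fixes the initial vertex of that lifted top edge. If two edges have commensurable stabilisers, then their initial vertices are equal or joined by a periodic Nielsen path. This is a Nielsen path and crosses no top edge. So the two edges have the same $y$, and the same initial vertex in $T_0$. Thus the edges with stabiliser in a given commensurability class form a star $Y$, oriented away from its centre. We call $Y$ a cylinder.

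The leaves of $Y$ lie in $\cV$, since $u_E$ is non-trivial. If its centre is not in $\cV$, then all edges at the centre belong to $Y$, and there are at least two. So the incidence graph $T_c$ between $\cV$ and the cylinders is a tree. The sets $Y\cap\cV$ are the maximal subsets of $\cV$, of size at least two, which are fixed by a non-trivial element of $M$. Hence $M$ acts on $T_c$.

An edge $(v,Y)$ of $T_c$ has non-trivial stabiliser in $F$, equivalently non-cyclic stabiliser in $M$, exactly when $v$ is the centre of $Y$ and $C_F(y)\neq1$. Collapse all these edges to obtain $T$. Then (i) holds. Edges of $T$ with commensurable stabilisers share a vertex, which gives (ii). The tree $T$ is cocompact and has no leaves, so it is minimal.

As an $F$-tree, $T$ is obtained from $T_0$ by giving a new centre to each cylinder whose centre is in $\cV$ and for which $C_F(y)=1$. Such a cylinder contains at most one edge from each $F$-orbit, and we find it by Lemma~\ref{basic}~(ii). The action of $t$ is computed from its action on the groups $F_v$. This gives the quotient graph of groups.

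Let $\Psi\colon M\to M'$ be an isomorphism and let $v\in\cV$. Apply Lemma~\ref{split} to the action of $M'$ on $T$ through $\Psi^{-1}$. It shows that $\Psi(M_v)$ is a fibred subgroup of $M'$. This subgroup is non-cyclic, and has degree less than $d$ by Macura's theorem. So its fibre fixes a unique vertex $v'\in\cV'$, and $\Psi(M_v)\leqslant M'_{v'}$. By symmetry, and because no $M_v$ contains another, equality holds. Thus $\Psi$ induces an equivariant bijection $\cV\to\cV'$, and (iii) follows.

If $H$ is commensurable with an edge stabiliser, let $v(H)$ be the image in $T$ of the corresponding cylinder. Otherwise $H$ fixes a unique vertex, which we take as $v(H)$. Nielsen moves bring the generators of $H$ to a form in which at most one lies outside $F$, and then Lemma~\ref{basic}~(iii) distinguishes the two cases. This proves (iv), and (v) is trivial.

\emph{Suppose $d=1$.} Then $[\phi]^k$ is a Dehn twist. By the work of Cohen and Lustig \cite{CL} (see \cite[Section~2.4]{AM}), $F$ acts minimally on a tree with maximal cyclic edge stabilisers, whose vertex stabilisers are exactly the non-abelian fixed subgroups of the representatives of $[\phi]^k$. Let $T$ be its tree of cylinders. This is the incidence graph between those fixed subgroups (\emph{black} vertices) and the maximal cyclic subgroups lying in at least two of them (\emph{white} vertices). The group $M$ acts on $T$, the quotient $F\backslash T$ is finite, there are no leaves, and:
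\begin{itemize}
\item for $v$ black, $F_v$ is non-abelian and is centralised by some $z_v\in M_v\cap Ft^k$;
\item for $w$ white, $F_w$ is maximal cyclic in $F$, determines $w$, and fixes all edges at $w$;
\item distinct neighbours $u,v$ of a white vertex have $z_u\neq z_v$.
\end{itemize}
These properties can be checked on a finite graph of free groups with an automorphism representing $[\phi]$. So we find such a tree by search. We use only these properties from now on.

Part (i) is clear. The stabilisers in $M_0=\langle F,t^k\rangle$ of adjacent vertices $v$ and $w$ are $F_v\times\langle z_v\rangle$ and $F_w\times\langle z_v\rangle$. The latter fixes all of the finitely many edges at $w$. Two distinct edges at $v$ have common stabiliser $\langle z_v\rangle$ in $M_0$. For distinct neighbours $u,v$ of $w$ we have $1\neq z_uz_v^{-1}\in F_w$, so $\langle z_u\rangle\cap\langle z_v\rangle=1$. This gives (ii), and shows that the fixed set of any non-trivial power of $z_v$ is the ball of radius $2$ about $v$.

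Suppose that $1\neq z\in M_0$ centralises a non-abelian free group. By (ii), $z$ is elliptic with bounded fixed set, so its centraliser fixes a vertex $v$. This vertex must be black, and $z\in\langle z_v\rangle$. So black vertices correspond to the commensurability classes of infinite cyclic subgroups centralising a non-abelian free group. Two black vertices are at distance $2$ if and only if their classes have commuting representatives. White vertices correspond to the maximal sets of black vertices pairwise at distance $2$. This description does not involve $p$, which proves (iii).

If $H$ is commensurable with some $\langle z_v\rangle$, put $v(H)=v$. If not, and a finite index subgroup of $H$ fixes a white vertex, this vertex is unique and we take it. Otherwise $H$ fixes a unique vertex. To compute $v(H)$, find a black vertex $v$ fixed by $H\cap M_0$, and test whether the projection of $H\cap M_0$ to $F_v$ is trivial or lies in an adjacent $F_w$. In the latter case compare $H\cap M_0$ with $\langle z_u\rangle$ for the neighbours $u$ of $w$. This proves (iv).

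If $M_e$ is a Klein bottle group, its outer automorphism group is finite. If $M_e\cong\Z^2$ and $w$ is the white end of $e$, then the neighbours $u$ of $w$ determine finitely many lines $\Q z_u$ in $M_e\otimes\Q$, at least two. Primitive vectors on these lines must go to primitive vectors on the corresponding lines for $e'$. This proves (v).

Finally, the centraliser of $A(M_e)$ fixes $w$, and $M_w$ is virtually $\Z^2$. So the centraliser in (vi) is computed inside $M_w$, and is isomorphic to $\Z^2$. The intersection of two of them contains $\langle z_v\rangle$ with finite index if $v$ is black and the edges are distinct. Otherwise it contains $M_0\cap M_w$ with finite index. In either case only finitely many cosets in $\Z^2$ are left to test for membership. \qed

By (ii), the stabiliser of a line of $T$ acts faithfully on it. Being torsion-free, it is cyclic. Also by (ii), distinct axes in $T$ have bounded intersection. We need two further lemmas.

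\begin{lem}\label{cent}
If $M$ is polynomial and $H\leqslant M$ is finitely generated and not contained in $F$, then one can compute generators of $C_M(H)$.
\end{lem}

\demo If $H$ is cyclic, use Lemma~\ref{basic}. Otherwise we induct on $d$. For $d=0$, either $M$ is virtually abelian, or $C_M(H)$ is the preimage of the centraliser of the image of $H$ in the virtually free group $M/\langle z\rangle$, because $p$ kills commutators. Centralisers of finite sets in hyperbolic groups are computable \cite{BuH}. Let $d\geqslant1$. If $H$ is elliptic in $T$, then $C_M(H)\leqslant M_{v(H)}$ and induction applies. If not, a non-trivial element of $C_M(H)$ would translate along the axis of a hyperbolic element of $H$. Then $H$ would preserve this axis and be cyclic. So $C_M(H)=1$. \qed

\begin{lem}\label{plus}
Let $V$ be polynomial of degree $d$, with fibre $F$, and let $y_1,\ldots,y_r\in V\setminus F$ satisfy $C_F(y_i)\neq1$. Then
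$$
V^+=\langle V,u_1,\ldots,u_r\mid [u_i,y_i]=1\ \ (i=1,\ldots,r)\rangle,\qquad p(u_i)=0,
$$
is a fibred group, polynomial of degree at most $\max\{d,1\}$.
\end{lem}

\demo By Bass--Serre theory, the new fibre is the free product of $F$ and finitely many groups $\langle u\rangle$, each $u$ being a $V$-conjugate of some $u_i$. Take $f\colon\Gamma\to\Gamma$ as above, with $k$ divisible by all $p(y_i)$. Its edges grow with degree at most $\max\{d,1\}$.

Each $u$ commutes with an element $s\in Ft^k$ which also commutes with some $1\neq a\in F$, not a proper power. The circuit of $a$ is invariant, so none of its terms grows. Hence it is a closed Nielsen path $\sigma$ based at a vertex $x$. The lift of $f$ corresponding to $s$ moves the lifts of $x$ along the axis of $a$ by some power $\sigma^m$. Attach to $\Gamma$ an edge $E$ ending at $x$, with $f(E)=E\sigma^m$, and a fixed loop at its initial vertex, representing $u$. Doing this for every $u$ gives a representative of the $k$-th power of the new monodromy. The new edges grow at most linearly. \qed

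\section{Exponential growth and rigid subgroups}\label{exp}

In this section $M$ is exponential. By \cite{Br,GaL,Gh,DL}, it is hyperbolic relative to a finite, possibly empty, family $\cP$ of non-cyclic polynomial fibred subgroups. A subgroup is \emph{elementary} if it is cyclic or conjugate into a member of $\cP$. As $M$ is torsion-free, each non-trivial element lies in a unique maximal elementary subgroup, and these subgroups are malnormal.

A \emph{peripheral family} $\cB$ consists of $\cP$ and finitely many pairwise non-conjugate maximal elementary subgroups which are cyclic. The group $M$ is also hyperbolic relative to $\cB$. Let $X$ be the cusped graph of $(M,\cB)$, obtained by attaching combinatorial horoballs to a Cayley graph \cite{GM}. It is locally finite, $M$ acts freely on it, and its balls are computable. We write $|x-y|$ for its metric. For some $\delta$ it satisfies
\begin{equation}\label{four}
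|x-y|+|z-w|\leqslant\max\{|x-z|+|y-w|,\ |x-w|+|y-z|\}+2\delta .
\end{equation}
A subgroup is \emph{parabolic} if it is conjugate into a member of $\cB$. Stabilisers of horoballs, and of points of $\partial X$, are elementary.

We use two standard facts about geodesic spaces satisfying (\ref{four}). First, the stable translation length $\ell(g)$ of an isometry satisfies
\begin{equation}\label{len}
|x-g^2x|\leqslant|x-gx|+\ell(g)+2\delta
\end{equation}
for all $x$; see \cite[Chapter~9]{CDP}. Second, for isometries $g_1,g_2$ and points $x,y$, put
$$
\Delta=\max_{i=1,2}\max\{|x-g_ix|,\ |y-g_iy|\}.
$$
Away from the ends of $[x,y]$, each $g_i$ agrees with a translation along $[x,y]$ up to a bounded multiple of $\delta$. Consequently there is a universal integer $\kappa$ such that the elements of
$$
K(g_1,g_2)=\{\,[g_1,g_2],\ \ g_1[g_1,g_2]g_1^{-1},\ \ g_2[g_1,g_2]g_2^{-1}\,\}
$$
move by at most $\kappa\delta$ every point of $[x,y]$ at distance at least $\kappa(\Delta+\delta)$ from both ends; see \cite{P,BS}. Note that if $\langle g_1,g_2\rangle\leqslant M$ is non-elementary then so is $\langle K(g_1,g_2)\rangle$, by malnormality.

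\begin{lem}\label{rh}
\begin{itemize}
\item[i)] The family $\cP$ is computable, and is preserved up to conjugacy by isomorphisms. No polynomial group is isomorphic to $M$.
\item[ii)] Given $\cB$, one can compute $\delta$, and decide whether a finitely generated subgroup is parabolic, generated by a loxodromic element, or non-elementary.
\item[iii)] One can compute $L$ such that $|x-y|\leqslant2\kappa\Delta+L$ for all $x,y\in X$, whenever $\langle g_1,g_2\rangle\leqslant M$ is non-elementary.
\item[iv)] One can decide whether a tuple generating a non-parabolic subgroup is conjugate to another given tuple.
\end{itemize}
\end{lem}

\demo Any subgroup $P\leqslant M$ isomorphic to a polynomial group is elementary. In degree $0$ this holds because $P$ has non-trivial centre. In higher degree, the vertex stabilisers of the tree of Proposition~\ref{tree} are elementary by induction, and the edge stabilisers are non-trivial. So all vertex stabilisers lie in one maximal elementary subgroup, which is normalised by $P$ and thus contains it. It follows that, up to conjugacy, $M$ is hyperbolic relative to only one family of subgroups isomorphic to non-cyclic polynomial groups.

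Dahmani and Guirardel \cite{DG2} give a procedure which, from a finite presentation, a solution to the word problem and generators of finitely many subgroups, stops exactly when the group is hyperbolic relative to these subgroups. It then returns a relative presentation and an isoperimetric constant. Running it on all finite families of non-cyclic polynomial fibred subgroups, we find $\cP$. Run on $\cB$, its output gives an explicit linear isoperimetric inequality for the cusped space \cite[Section~3]{GM}, and hence $\delta$.

By (\ref{len}), $g$ is loxodromic if and only if $|1-g^{2m}|>|1-g^m|+2\delta$ for some $m$. A subgroup is non-elementary if and only if it is non-abelian and contains a loxodromic element. So each of the three alternatives in (ii) is recognisable, and exactly one holds.

For (iii), it suffices to bound the length of a geodesic edge path whose vertices are moved by at most $\kappa\delta$ by a set $K$ generating a non-elementary subgroup. Its first vertex has depth at most $\kappa\delta$, since $K$ preserves no horoball. So, up to the action of $M$, there is a computable finite list of possibilities for this vertex and for $K$. For each of them there are only finitely many such paths: otherwise K\"onig's lemma would give a ray whose endpoint is fixed by $K$. We list these paths by increasing length until there are none.

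In (iv), the cyclic case follows from Lemma~\ref{basic}. In the non-elementary case, find two words in the first tuple which generate a non-elementary subgroup. If $g$ conjugates the first tuple to the second, we know how far these two elements move the vertices $1$ and $g^{-1}$. So (iii) bounds $|1-g|$. \qed

We now write the conclusion of the Bestvina--Paulin argument as a system of inequalities. Let $R\leqslant M$ be a non-elementary subgroup with a finite generating tuple $S$, and let $\cK$ be a finite family of finitely generated subgroups of $R$. The group $R$ acts freely on $\Omega=R\times R\times([0,1]\cap\Q)$, by left multiplication on the first two factors. Identify $u\in R$ with $(u,u,0)$. Consider the following conditions on real unknowns $\rho(x,y)$, for $x,y\in\Omega$.
\begin{itemize}
\item[a)] $\rho$ is an $R$-invariant pseudometric, and for $x=(u,v,r)$ we have $\rho(u,x)=r\rho(u,v)$ and $\rho(x,v)=(1-r)\rho(u,v)$.
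\item[b)] $\rho(1,s)\leqslant2$ for all $s\in S$, and $\max_{s\in S}\rho(x,sx)\geqslant1$ for all $x\in\Omega$.
\item[c)] $\rho$ satisfies (\ref{four}) with $\delta=0$.
\item[d)] $\rho(1,g^2)\leqslant\rho(1,g)$ for all $g$ in a member of $\cK$.
\item[e)] $\rho(x,y)\leqslant2\kappa\max_{i}\max\{\rho(x,g_ix),\rho(y,g_iy)\}$ for all $x,y\in\Omega$ and all $g_1,g_2\in R$ generating a non-elementary subgroup.
\end{itemize}
This is a recursively enumerable list of conditions, each of which is a finite disjunction of non-strict rational linear inequalities. We call $(R,\cK)$ \emph{rigid} if they have no common solution.

\begin{lem}\label{rigid}
\begin{itemize}
\item[i)] Rigidity is recognisable.
\item[ii)] Suppose that $R$ fixes a point whenever it acts on an $\mathbb{R}$-tree with elementary arc stabilisers and with the members of $\cK$ elliptic. Then $(R,\cK)$ is rigid.
\item[iii)] If $(R,\cK)$ is rigid, then $R$ fixes a point whenever it acts on a simplicial tree with cyclic edge stabilisers and with the members of $\cK$ elliptic.
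\item[iv)] Let $\bM,\bM'$ be exponential marked groups with peripheral families $\cB,\cB'$. Suppose that $(R,\cK)$ is rigid, and that each member of $\cK$ is parabolic or is generated by a conjugate of some $h_l$. One can compute a finite set of tuples in $M'$ containing a conjugate of $\Psi(S)$, for every isomorphism $\Psi\colon M\to M'$ which matches $\cB$ with $\cB'$ and $h$ with $h'$ up to conjugacy.
\end{itemize}
\end{lem}

\demo Each unknown is bounded by finitely many conditions from (a) and (b). So, by a diagonal argument, there is a solution if every finite subsystem has one. Finite subsystems are decided by linear programming. This proves (i).

A solution is a $0$-hyperbolic pseudometric, so it gives an action of $R$ on the $\mathbb{R}$-tree spanned by the image of $\Omega$. By (a), this image is dense in every arc. By (b) there is no fixed point. By (d) and Serre's lemma, the members of $\cK$ are elliptic. By (e), any two elements fixing a non-degenerate arc generate an elementary subgroup, so arc stabilisers are elementary. This proves (ii).

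Now let $R$ act on a geodesic space, and suppose that $\lambda=\inf_x\max_{s\in S}|x-sx|$ is positive. Choose a point $o$ moved at most $2\lambda$ by $S$. Map $\Omega$ equivariantly to the space, sending $(u,v,r)$ to the point at proportion $r$ along a geodesic from $uo$ to $vo$. Let $\rho$ be the pulled back distance divided by $\lambda$. Then (a) and (b) hold.

For an action as in (iii) without a fixed point, $\lambda>0$, and (c) and (d) hold. So does (e), since otherwise the non-elementary group $\langle K(g_1,g_2)\rangle$ would fix an edge. This proves (iii).

For (iv), find an inconsistent finite subsystem. By Farkas' lemma it remains inconsistent when each inequality is relaxed by a small rational $\varepsilon>0$, and we can find such an $\varepsilon$. Apply the construction above to the action of $R$ on the cusped graph $X'$ through $\Psi$. Here $\lambda>0$ because the action is free and simplicial. Conditions (c), (d) and (e) hold with errors at most
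$$
2\delta'/\lambda,\qquad(\ell(\Psi(g))+2\delta')/\lambda,\qquad L'/\lambda,
$$
by (\ref{four}), (\ref{len}) and Lemma~\ref{rh}~(iii). For each $g$ occurring in an instance of (d) in our subsystem, $\Psi(g)$ is parabolic or conjugate to a known word in some $h'_l$. So $\ell(\Psi(g))$ has a computable bound independent of $\Psi$. As one of the errors must exceed $\varepsilon$, we obtain a computable bound $\lambda\leqslant\lambda_0$.

The group $\Psi(R)$ preserves no horoball, so $o$ has depth at most $2\lambda_0$. After a conjugation we have $|1-o|\leqslant2\lambda_0+1$. Then $\Psi(S)$ lies in the finite ball of radius $6\lambda_0+2$ about $1$. \qed

The next definition resembles that of a graph of groups, but asks for no injectivity of edge maps. This makes it easy to recognise.

\begin{defn}\label{dec}\emph{
A \emph{rigid decomposition} of $(M,\cB,h)$ is a finite connected bipartite graph with the following data.
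\begin{itemize}
\item The black vertices $i$ correspond bijectively to the members $B_i$ of $\cB$.
\item Each white vertex $j$ carries a finitely presented group $\hat R_j$ and a homomorphism $\hat R_j\to M$ with non-elementary image $R_j$.
\item Each edge $e$, from $j$ to $i$, carries a tuple $r_e$ in $\hat R_j$, a tuple $b_e$ in $B_i$ not contained in $F$, and an element $t_e\in M$ such that $t_eb_et_e^{-1}$ is the image of $r_e$.
\item Each $h_l$ is assigned to a vertex, and is replaced by a conjugate lying in the corresponding $B_i$ or $R_j$. This vertex is black if $\langle h_l\rangle$ is parabolic.
\end{itemize}
Let $\Pi$ be the groupoid generated by the vertex groups $B_i,\hat R_j$ and by arrows $t_e$, subject to $t_eb_et_e^{-1}=r_e$. We require that the natural map $\Pi\to M$ be an isomorphism on the group of loops at a vertex. We also require that each $(R_j,\cK_j)$ be rigid, where $\cK_j$ consists of the subgroups generated by the tuples $r_e$ at $j$ and by the tuples $h_l$ assigned to $j$.
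}\end{defn}

Being a rigid decomposition is recognisable, by Lemma~\ref{rigid}~(i) and because one can search for an inverse to a homomorphism between finitely presented groups.

To prove existence we use two results of Guirardel and Levitt \cite[Section~3.3 and Theorem~9.9]{GL2}. Let $G$ be torsion-free and hyperbolic relative to a finite family $\cB$ of finitely generated subgroups, and let $\mathcal{H}$ be another finite family of finitely generated subgroups. Splittings are taken over elementary subgroups, with the members of $\cB\cup\mathcal{H}$ elliptic.
\begin{itemize}
\item[(J1)] If $G$ is one-ended, it has a minimal bipartite splitting, the canonical JSJ tree, whose edge groups are finitely generated and elliptic in every splitting. Vertices of one colour have distinct maximal elementary stabilisers. A vertex group of the other colour is non-elementary, and is hyperbolic relative to its incident edge groups and the conjugates of members of $\cB$ fixing only that vertex. Either it is the group of a compact hyperbolic surface, with cyclic incident edge groups, or it is elliptic in every splitting.
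\item[(J2)] If $G$ acts on an $\mathbb{R}$-tree without a fixed point, with elementary arc stabilisers and with the members of $\cB\cup\mathcal{H}$ elliptic, then $G$ has a non-trivial splitting.
\end{itemize}

\begin{prop}\label{jsj}
Given an exponential marked group $\bM$, one can compute a peripheral family $\cB$ of fibred subgroups and a rigid decomposition of $(M,\cB,h)$. The family $\cB$ is preserved, up to conjugacy, by all isomorphisms $M\to M'$.
\end{prop}

\demo The normal subgroup $F$ is not elementary, so Lemma~\ref{split} applies to every non-trivial minimal splitting over elementary subgroups. In particular $M$ is one-ended. No surface vertex occurs in (J1): after collapsing the edges away from its orbit, Lemma~\ref{split} would make its stabiliser fibred, whereas fibred groups have Euler characteristic zero. So all vertex groups in (J1) are elliptic in every splitting.

By a \emph{cyclic splitting} we mean a non-trivial minimal splitting of $M$ over cyclic groups in which the members of $\cP$ are elliptic. Let $\cZ$ represent the conjugacy classes of cyclic maximal elementary subgroups which contain an edge group of a cyclic splitting. These subgroups are fibred. The JSJ tree relative to $\cP$ maps equivariantly onto every cyclic splitting, so each edge of such a splitting is fixed by an edge group of the JSJ tree. Hence the members of $\cZ$ are vertex groups of the JSJ tree. So $\cZ$ is finite, and its members are elliptic in every cyclic splitting. Put $\cB=\cP\cup\cZ$. It is preserved by isomorphisms.

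We show that $(M,\cB,h)$ has a rigid decomposition. Take the tree (J1) for $\cB$ and the subgroups $\langle h_l\rangle$. By the definition of $\cZ$, its elementary vertex groups are conjugate to members of $\cB$. For each member $B$ which does not occur, add a black leaf to the quotient graph, with vertex and edge group $B$. The white vertex groups are finitely generated, hence finitely presented by coherence. No edge group lies in $F$. A white vertex group $R_j$ is hyperbolic relative to its incident edge groups, and its elementary subgroups are those which are elementary in $M$. It has no non-trivial splitting relative to $\cK_j$, since that would refine the JSJ tree. By (J2) and Lemma~\ref{rigid}~(ii), $(R_j,\cK_j)$ is rigid.

It remains to compute $\cZ$, since a rigid decomposition can then be found by search. Cyclic splittings come from $[\phi]$-invariant free splittings of $F$, so they can be enumerated. By Lemmas~\ref{basic} and~\ref{rh}, we can therefore enumerate $\cZ$. Search for a subset $\cZ_0\subseteq\cZ$ and a rigid decomposition of $(M,\cP\cup\cZ_0,\emptyset)$. The search stops, by the previous paragraph. We claim that $\cZ_0=\cZ$.

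Let $U$ be a cyclic splitting. Each $B_i$ fixes a vertex $o_i$ of $U$. By Lemma~\ref{rigid}~(iii), each $R_j$ fixes a vertex $o_j$. The translates of the segments $[o_j,t_eo_i]$ have connected union, because loops in $\Pi$ map onto $M$. So they cover $U$. Each of these segments is fixed by a conjugate of some $b_e$. Hence every edge group of $U$ lies in a conjugate of some $B_i$, which proves the claim. \qed

\section{The induction: proof of Theorem~\ref{main}}\label{pf}

{\it Proof of Theorem~\ref{main}.} Let $\bM$ and $\bM'$ be marked groups, and compute the growth type and the degree of each. If these differ, there is no isomorphism, by Lemma~\ref{rh}~(i) and Macura's theorem, and we only need to solve $(\bM,\bM)$. So assume they agree.

Degree $0$ is Proposition~\ref{centre}. Proposition~\ref{step} below reduces a pair of degree $d\geqslant1$ to finitely many pairs of smaller degree, and so solves all polynomial pairs by recursion. Proposition~\ref{last} then solves the exponential pairs. \qed

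\begin{prop}\label{step}
Given an algorithm solving the polynomial pairs of degree less than $d$, where $d\geqslant1$, one can solve those of degree $d$, uniformly in $d$.
\end{prop}

\demo Compute the graphs of groups of Proposition~\ref{tree} for $M$ and $M'$. For an oriented edge $e$ of the quotient graph, with origin $v$, we regard $M_e=M_{\bar e}$ as a subgroup of $M_v$, and put $A_e=A(M_e)$. Call $e$ \emph{large} if $A_e$ has infinite index in its centraliser in $M_v$. This only happens when $d\geqslant2$ and a generator $y_e$ of $M_e$ commutes with a non-trivial element of $F_v$. Put
$$
C_e=A_e\ \text{ if $e$ is large,}\qquad C_e=C_{M_v}(A_e)\ \text{ otherwise.}
$$
The group $C_e$ is torsion-free and has $A_e$ as a central subgroup of finite index, so it is free abelian. For edges $e,f$ with origin $v$ and $g\in M_v$, we can compute $C_e$ and $C_e\cap gC_fg^{-1}$. This follows from Lemma~\ref{basic} if $d\geqslant2$, and from Proposition~\ref{tree}~(vi) if $d=1$.

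We work in the fundamental groupoid based at the vertices and at the midpoints of edges. The \emph{turn} $[e,g,f]$ is the element which goes from the midpoint of $e$ to $v$, follows $g$, and goes on to the midpoint of $f$. For $c,c^*\in M_v$ we write $c[e,g,f]c^*=[e,cgc^*,f]$. A loop at the midpoint of $e$ either lies in $M_e$ or has a reduced expression $\tau_1\cdots\tau_m$ as a product of turns, following a geodesic of $T$. We can compute one, since membership in edge groups is decidable. By the normal form theorem, the other reduced expressions are obtained by replacing each $\tau_i$ with $b_{i-1}\tau_ib_i^{-1}$, where the $b_i$ lie in the edge groups and $b_0=b_m=1$.

By Proposition~\ref{tree}~(iii) and \cite{Bas}, every isomorphism $M\to M'$ is induced, up to an inner automorphism, by an isomorphism $\Psi$ of graphs of groups. This consists of a graph isomorphism, written $e\mapsto e'$ and $v\mapsto v'$, isomorphisms $\Psi_e=\Psi_{\bar e}\colon M_e\to M'_{e'}$ and $\Psi_v\colon M_v\to M'_{v'}$, and elements $x_e\in M'_{v'}$, such that
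\begin{equation}\label{bass}
\Psi_v(b)=x_e\Psi_e(b)x_e^{-1}\qquad(b\in M_e).
\end{equation}
Conversely, all such data define an isomorphism. It acts on turns by
$$
\Psi[e,g,f]=[e',\,x_e^{-1}\Psi_v(g)x_f,\,f'].
$$

\medskip\noindent\emph{Step 1: finitely many patterns.} There are finitely many graph isomorphisms. An inner automorphism of $M'_{e'}$ can be absorbed into $x_e$ and $x_{\bar e}$, so we may take each $\Psi_e$ from the finite list of Proposition~\ref{tree}~(v). We now place the tuples. Whenever $h_l$ and $h'_l$ fall into different cases below, there is no isomorphism.

If $\langle h_l\rangle$ is elliptic, use the vertex $v(\langle h_l\rangle)$ to regard $h_l$ as a tuple in a vertex group $M_v$, well defined up to conjugacy in $M_v$. Do the same for $h'_l$. Every isomorphism $\bM\to\bM'$ satisfies:
\begin{itemize}
\item[(V)] $q'\Psi_v=q$ on $M_v$, and $\Psi_v(h_l)$ is conjugate to $h'_l$ in $M'_{v'}$ for each $h_l$ placed at $v$.
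\end{itemize}

If $\langle h_l\rangle$ is not elliptic, choose a word $w$ in $h_l$ which is hyperbolic, with axis $\alpha$, and use the same word for $h'_l$. Suppose that some entry of $h_l$ does not preserve $\alpha$, and let $s$ be the first such entry. The projection of $s\alpha$ to $\alpha$ is a finite segment. Take as base edge the edge of $\alpha$ which leaves the first point of this segment in the direction of $w$. This choice is preserved by isomorphisms. If instead all entries preserve $\alpha$, then $\langle h_l\rangle$ is cyclic. Take any edge of $\alpha$ as base edge. Modulo the centraliser of $h'_l$ there are finitely many candidates for its image, and we choose one.

The base edge turns $h_l$ into a tuple of loops at the midpoint of an edge $e$, well defined up to conjugacy in $M_e$. Similarly for $h'_l$. Write the entries in reduced form. An isomorphism compatible with our choices sends $h_l$ to $bh'_lb^{-1}$ for some $b\in M'_{e'}$. So corresponding entries $\tau_1\cdots\tau_m$ and $\tau'_1\cdots\tau'_m$ run over corresponding edges, and $\Psi(\tau_i)=b_{i-1}\tau'_ib_i^{-1}$, with $b_i$ in the edge groups and $b_0=b_m=b$.

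Write $b_i=a_is_i$, with $a_i$ in the relevant group $A'$ and $s_i$ in a fixed transversal, of size at most two. Choose the $s_i$, with the same $s_0=s_m$ for all entries. Conjugate $h'_l$ by $s_0$, and replace $\tau'_i$ with $s_{i-1}\tau'_is_i^{-1}$. The condition becomes:
\begin{itemize}
\item[(H)] for each non-elliptic $h_l$ there is $a\in A'_{e'}$ with the following properties. For every entry $\tau_1\cdots\tau_m$ there are $a_i$ in the groups $A'$, with $a_0=a_m=a$, such that $\Psi(\tau_i)=a_{i-1}\tau'_ia_i^{-1}$. For every entry $g\in M_e$, with corresponding entry $g'$, we have $\Psi_e(g)=ag'a^{-1}$.
\end{itemize}
Finally, we need:
\begin{itemize}
\item[(Q)] $q'\Psi=q$ on $M$.
\end{itemize}

Call a consistent set of the choices above a \emph{pattern}. We can list the finitely many patterns. Up to inner automorphisms, the isomorphisms $\bM\to\bM'$ are exactly the maps induced by solutions $(\Psi_v,x_e)$ of (\ref{bass}), (V), (H) and (Q) for some pattern.

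\medskip\noindent\emph{Step 2: the conditions at a vertex.} Fix a pattern. Condition (H) implies:
\begin{itemize}
\item[(T)] $\Psi(\tau)\in C'_{e'}\tau'C'_{f'}$, for each of the turns $\tau=[e,g,f]$ occurring in (H) and the corresponding turn $\tau'=[e',g',f']$.
\end{itemize}
Conditions (\ref{bass}), (V) and (T) involve one vertex at a time. We solve them at $v$. We may assume that large edges correspond to large edges, as otherwise (\ref{bass}) has no solution.

Let $V^+$ be obtained from $V=M_v$ by adjoining a letter $u_e$ commuting with $y_e$, for each large edge $e$ with origin $v$. Its degree is less than $d$: if $d=1$ nothing has been added, and if $d\geqslant2$ we apply Lemma~\ref{plus}. Let $r\colon V^+\to V$ be the retraction killing the $u_e$. For $e$ large, put $\mathbf{a}_e=\mathbf{b}_e=(y_e,u_e)$. For the other edges, let $\mathbf{a}_e$ and $\mathbf{b}_e$ be generating tuples of $A_e$ and $M_e$, respectively. The centraliser of $u_e$ in $V^+$ is $\langle y_e,u_e\rangle$, as one sees by writing $V^+$ as an amalgam over $\langle y_e\rangle$ with this group as one factor. Hence, for every $e$,
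\begin{equation}\label{ret}
C_e\leqslant C_{V^+}(\mathbf{a}_e)\qquad\text{and}\qquad r(C_{V^+}(\mathbf{a}_e))=C_e .
\end{equation}
Let $\mathbf{V}^+$ be $V^+$ marked by the tuples $\mathbf{b}_e$, by the $h_l$ placed at $v$, and by one tuple $(\mathbf{a}_e,\,g\mathbf{a}_fg^{-1})$ for each turn $[e,g,f]$ at $v$ occurring in (T). Define $\mathbf{V}'^+$ in the same way, transporting the generators of the edge groups by the maps $\Psi_e$.

A solution $(\Psi_v,x_e)$ at $v$ extends to $V^+$ by $u_e\mapsto x_eu_{e'}x_e^{-1}$. If $x_e^{-1}\Psi_v(g)x_f=cg'c^*$ with $c\in C'_{e'}$ and $c^*\in C'_{f'}$, then the extension sends the tuple of $[e,g,f]$ to the conjugate by $x_ec$ of the tuple of $[e',g',f']$. So it is an isomorphism $\mathbf{V}^+\to\mathbf{V}'^+$.

Conversely, let $\Psi^+\colon\mathbf{V}^+\to\mathbf{V}'^+$ be an isomorphism, and choose $\xi_e$ with $\Psi^+(\mathbf{b}_e)=\xi_e\mathbf{b}'_{e'}\xi_e^{-1}$. The map $\Psi^+$ sends $\ker r$ onto $\ker r'$, so it induces an isomorphism $\Psi_v\colon V\to V'$. With $x_e=r'(\xi_e)$, conditions (\ref{bass}) and (V) hold. Since the tuple of $[e,g,f]$ is sent to a conjugate of that of $[e',g',f']$, we have
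$$
\xi_e^{-1}\Psi^+(g)\xi_f\in C_{V'^+}(\mathbf{a}'_{e'})\;g'\;C_{V'^+}(\mathbf{a}'_{f'}).
$$
Applying $r'$ and (\ref{ret}) gives (T). By hypothesis we can solve $(\mathbf{V}^+,\mathbf{V}'^+)$. So we can decide whether there is a solution at $v$, and find one.

Now take $\bM'=\bM$ and the identity pattern. The solutions at $v$ then form a group $G_v$. By the last two paragraphs, $G_v$ is a quotient of the group of all $(\Psi^+,(\xi_e))$, which is an extension of $Aut(\mathbf{V}^+)$ by $\prod_eC_{V^+}(\mathbf{b}_e)$. So $G_v$ is generated by the images of lifts of generators of $Aut(\mathbf{V}^+)$, together with the elements for which $\Psi_v=Id$ and each $x_e\in C_e$ centralises $M_e$. Thus we can compute generators $\Theta_1,\ldots,\Theta_s$ of $G=\prod_vG_v$. For any pattern, the solutions of (\ref{bass}), (V) and (T) form the empty set or a coset $\Psi_0G$, and we can find $\Psi_0$.

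\medskip\noindent\emph{Step 3: the remaining conditions are linear.} Let $\Theta=(\Theta_v,x_e)\in G$. The automorphism $c\mapsto x_e^{-1}\Theta_v(c)x_e$ of $M_v$ fixes $A_e$ pointwise. So it preserves $C_e$, and fixes it pointwise, because $C_e$ is free abelian and $A_e$ has finite index. Hence, for each turn $\tau=[e,g,f]$ in (T), the action of $G$ on $C_e\tau C_f$ commutes with the transitive action of the abelian group $C_e\times C_f$. So $G$ acts on this set by translations, and $[G,G]$ fixes $\tau$. Similarly, $\Theta\mapsto q(x_e)$ is a homomorphism. Replacing $\Psi_0$ with $\Psi_0\Theta$ changes the value of $q'\Psi_0$ on a loop by the sum of $q(x_f)-q(x_e)$ over its turns.

Therefore the validity of (H) and (Q) for $\Psi_0\Theta$ depends only on the class of $\Theta$ modulo $[G,G]$, and we may take $\Theta=\Theta^{\mathbf{n}}=\Theta_1^{n_1}\cdots\Theta_s^{n_s}$. For each turn in (T) we have
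$$
\Psi_0\Theta^{\mathbf{n}}(\tau_i)=c_i(\mathbf{n})\,\tau'_i\,c^*_i(\mathbf{n}),
$$
where $c_i$ and $c_i^*$ are affine maps from $\Z^s$ to the groups $C'$. Their coefficients are found by search. The equation for $\tau_i$ in (H) says that $(c_i(\mathbf{n}),c^*_i(\mathbf{n}))$ is congruent to $(a_{i-1},a_i^{-1})$ modulo the subgroup $\{(c,c^*)\mid c\tau'_ic^*=\tau'_i\}$. For $\tau'_i=[e',g',f']$, this subgroup is computed from $C'_{e'}\cap g'C'_{f'}g'^{-1}$. The equations $\Psi_e(g)=ag'a^{-1}$ are linear in $a$, since $A'_{e'}$ is abelian and normal in $M'_{e'}$. Condition (Q), imposed on generators of $M$, is linear in $\mathbf{n}$. So (H) and (Q) form a finite linear Diophantine system in $\mathbf{n}$ and the $a_i$. We solve it, and obtain one isomorphism for each pattern that admits one.

Let $N\leqslant G$ be the group of solutions of (H) and (Q) for $\bM'=\bM$ and the identity pattern. It contains $[G,G]$, and the corresponding homogeneous system gives a basis of the lattice $\{\mathbf{n}\mid\Theta^{\mathbf{n}}\in N\}$. So $N$ is the normal closure of the commutators $[\Theta_i,\Theta_j]$ and finitely many known elements $\Theta^{\mathbf{n}}$.

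Two solutions for the same pattern differ by an element of $N$. Let $\pi\colon G\to Aut(M)$ be the action on loops at a base vertex. Then the cosets of $\pi(N)Inn(M)$ through the isomorphisms we have found contain all isomorphisms $\bM\to\bM'$. Taking $\bM'=\bM$, we see that $\pi(N)Inn(M)$ has finite index in $Aut(\bM)$. Lemma~\ref{kernel} computes generators for it. \qed

\begin{prop}\label{last}
Given an algorithm solving all polynomial pairs, one can solve all exponential pairs.
\end{prop}

\demo Compute the families $\cB,\cB'$ and the rigid decompositions of Proposition~\ref{jsj}. Call a homomorphism $\Psi\colon M\to M'$ \emph{admissible} if it maps each $B_i$ isomorphically onto a conjugate of a member of $\cB'$, satisfies $q'\Psi=q$ on each $B_i$, and sends each $h_l$ to a conjugate of $h'_l$. Isomorphisms $\bM\to\bM'$ are admissible. So are compositions of admissible maps, and inverses of admissible bijections. Call two admissible maps \emph{equivalent} if their restrictions to each $R_j$ are conjugate.

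Let $\mathbf{B}_i$ be $B_i$ marked by the tuples $b_e$ at $i$ and by the $h_l$ assigned to $i$. Let $G$ be the group of families $(\Theta_i,x_e)$ with $\Theta_i\in Aut(\mathbf{B}_i)$, $x_e\in B_i$ and $\Theta_i(b_e)=x_eb_ex_e^{-1}$. It is an extension of $\prod_iAut(\mathbf{B}_i)$ by $\prod_eC_{B_i}(b_e)$. So we can compute generators of $G$, by hypothesis and Lemma~\ref{cent}. The group $G$ acts on the groupoid $\Pi$, by the identity on each $\hat R_j$, by $\Theta_i$ on $B_i$, and by $t_e\mapsto t_ex_e^{-1}$. This gives a homomorphism $\pi\colon G\to Aut(M)$, whose image consists of admissible maps.

\medskip\noindent\emph{\textbf{Claim:}} if $\Psi$ and $\tilde\Psi$ are equivalent admissible maps, then $\tilde\Psi$ is conjugate to $\Psi\pi(\Theta)$ for some $\Theta\in G$.

\medskip
Write $\tilde\Psi=g_j\Psi(\cdot)g_j^{-1}$ on $R_j$. Each black vertex $i$ meets an edge $e$, and the non-trivial tuples $\Psi(b_e)$ and $\tilde\Psi(b_e)$ are conjugate. So the maximal elementary subgroups $\Psi(B_i)$ and $\tilde\Psi(B_i)$ are conjugate, and $\tilde\Psi=g_i\Psi\Theta_i(\cdot)g_i^{-1}$ on $B_i$ for some $g_i\in M'$ and $\Theta_i\in Aut(B_i)$. For every edge $e$ from $j$ to $i$, the element
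$$
g_i^{-1}\tilde\Psi(t_e)^{-1}g_j\Psi(t_e)
$$
conjugates $\Psi(b_e)$ to $\Psi\Theta_i(b_e)$. By malnormality it equals $\Psi(x_e)$ for some $x_e\in B_i$, and then $\Theta_i(b_e)=x_eb_ex_e^{-1}$. Malnormality also shows that $\Theta_i$ preserves the $B_i$-conjugacy class of each $h_l$ assigned to $i$, and $\Theta_i$ clearly preserves $q$. So $\Theta=(\Theta_i,x_e)\in G$. Since $\tilde\Psi(t_e)=g_j\Psi(t_ex_e^{-1})g_i^{-1}$, the elements $g_i,g_j$ cancel along any loop in $\Pi$, except at its base vertex. This proves the claim.

\medskip
Next we compute a finite list $\mathcal{L}$ of admissible maps such that every admissible bijection is equivalent to one of them. For each $j$, Lemma~\ref{rigid}~(iv) gives finitely many candidates for the image of a generating tuple of $\hat R_j$. Choose one for each $j$, and perform the following tests, using Lemma~\ref{rh}. If one fails, discard the choice.

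Test that the relators of each $\hat R_j$ are satisfied, and that each $h_l$ assigned to a white vertex goes to a conjugate of $h'_l$. For each black vertex $i$, test that there is one member $B'$ of $\cB'$ into which we can conjugate the image of each $r_e$ with $e$ at $i$, and each $h'_l$ with $h_l$ assigned to $i$, and that all these tuples are non-trivial. By malnormality, the resulting tuples in $B'$ are well defined up to conjugacy in $B'$. They make it a marked group $\mathbf{B}'$. Test that $\mathbf{B}_i$ is isomorphic to $\mathbf{B}'$, and find an isomorphism.

If all tests succeed, send each $t_e$ to an element conjugating the image of $b_e$ to that of $r_e$. This defines a map on $\Pi$, and hence an admissible map $M\to M'$, which we put in $\mathcal{L}$. The candidates coming from an admissible bijection pass all the tests, so $\mathcal{L}$ is as required. In the same way, compute a list $\mathcal{L}'$ of maps $M'\to M$.

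We must pick out the bijections in $\mathcal{L}$. Call $\Psi\in\mathcal{L}$ \emph{good} if $\Psi\Psi'$ is equivalent to the identity of $M'$ for some $\Psi'\in\mathcal{L}'$, and define good members of $\mathcal{L}'$ symmetrically. This is decidable by Lemma~\ref{rh}~(iv). A bijection is good, because its inverse is equivalent to a member of the other list. A good map is surjective, because $\Psi\Psi'$ is an automorphism by the claim. Also by the claim, an admissible map equivalent to a bijection is a bijection. So if either list has no good member, then $\bM$ and $\bM'$ are not isomorphic. If both have one, then $M$ and $M'$ surject onto each other, and all good maps are bijective because these groups are Hopfian.

Thus, up to inner automorphisms, the isomorphisms $\bM\to\bM'$ are the maps $\Psi\pi(\Theta)$ with $\Psi\in\mathcal{L}$ good, $\Theta\in G$ and $q'\Psi\pi(\Theta)=q$. Since $q'\Psi=q$ on each $B_i$, we have
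$$
q'\Psi\pi(\Theta)=q'\Psi+\omega(\Theta),
$$
where $\omega(\Theta)\in Hom(M,\Z)$ is induced by the map on $\Pi$ which kills the vertex groups and sends $t_e$ to $-q(x_e)$. The map $\omega\colon G\to Hom(M,\Z)$ is a homomorphism, known on the generators. So for each good $\Psi$ we can decide whether $\omega(\Theta)=q-q'\Psi$ has a solution, and find one. The other solutions differ from it by elements of $N=\ker\omega$, and linear algebra gives finitely many normal generators of $N$. Taking $\bM'=\bM$ shows that $\pi(N)Inn(M)$ has finite index in $Aut(\bM)$. Lemma~\ref{kernel} computes generators for it, and the pair is solved. \qed

\end{document}
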